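# The hyperdeterminant is hard in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Hillar and Lim that deciding whether the hyperdeterminant of a 3-tensor vanishes is NP-hard. The reduction is deterministic and works for $n\times n\times n$ tensors, even symmetric ones. Approximating the magnitude of the hyperdeterminant is #P-hard, and polynomial-size circuits for three-dimensional hyperdeterminants would imply VP = VNP. In contrast, we show unconditionally that the $n\times n\times n$ hyperdeterminant is not VNP-hard under projections.

## 1. Introduction

A tensor $T$ of format $n_1\times\dots\times n_d$, with all $n_i\ge2$, is a multilinear form on $\mathbb C^{n_1}\times\dots\times\mathbb C^{n_d}$. A *singular point* of $T$ is a tuple of nonzero vectors, taken up to scalars, at which all first partial derivatives vanish. The tensor is *degenerate* if it has a singular point.

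A format is *admissible* if $n_i-1\le\sum_{j\ne i}(n_j-1)$ for all $i$. It is a *boundary format* if equality holds for some $i$. In an admissible format, the degenerate tensors are the zeros of an irreducible integer polynomial, the *hyperdeterminant* $\operatorname{Det}$ [GKZ]. This is not Cayley's combinatorial hyperdeterminant, whose hardness is well known.

Hillar and Lim conjectured that deciding $\operatorname{Det}T=0$ is NP-hard for 3-tensors [HL, Conjectures 1.9 and 13.1]. They also conjectured that:

- the distance to $\{\operatorname{Det}=0\}$ is NP-hard to approximate;
- $|\operatorname{Det}|$ is #P-hard on 0/1 tensors;
- $\operatorname{Det}$ is VNP-hard over $\mathbb C$;
- all these statements hold in the cubical format $n\times n\times n$.

### Previous results

The best previous hardness theorem is due to Narayanan [N]. It says that vanishing is NP-hard under *randomized* reductions for tensors of order *at least four*. Joux and Narayanan [JN] reduced the solution of generic multilinear systems to computing hyperdeterminants. Majumdar [M] studied real singular points of 3-tensors and left deterministic hardness of the hyperdeterminant open, even in boundary format.

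For upper bounds, vanishing is an instance of Hilbert's Nullstellensatz. It therefore lies in the counting hierarchy [AGS], and in AM under the generalized Riemann hypothesis [Ko].

### New results

The NP-complete problem PARTITION asks whether positive integers $w_1,\dots,w_h$ of total $2W$ have a subfamily of total $W$.

**Theorem A.** Given a PARTITION instance and an admissible format of order $d\ge3$ whose third largest side is at least $2h+1$, one can construct an integer tensor $T$ of that format such that:

- for a yes-instance, $T$ has a rational singular point;
- for a no-instance, every degenerate complex tensor differs from $T$ by at least 1 in some entry.

The construction is deterministic and takes time polynomial in the length of the instance and the number of entries. In format $n\times n\times n$ with $n$ even, $T$ can be taken symmetric.

Thus deciding $\operatorname{Det}T=0$ is NP-hard under many-one reductions in the formats $n\times n\times n$ and $(2n-1)\times n\times n$, and in the cubical format of each fixed order $d\ge3$. It is also NP-hard to approximate the distance to $\{\operatorname{Det}=0\}$ within any factor, or within additive error $1/3$.

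The integer $\operatorname{Det}T$ can have exponentially many digits. We therefore state counting hardness for its logarithm, so that output length plays no role.

**Theorem B.** The following problems are #P-hard under deterministic Turing reductions.

1. Given a nondegenerate $T\in\mathbb Z^{n\times n\times n}$, approximate $\log_2|\operatorname{Det}T|$ within additive error $2^{n/2}$.
2. Given a nondegenerate 0/1 tensor $T$ of order three and boundary format, approximate $\log_2|\operatorname{Det}T|$ within additive error $1/5$.

Circuits below are arithmetic circuits over $\mathbb C$, with no degree restriction. We write $\overline{\mathrm{VP}}$ for the class of polynomial-degree families whose members are coefficientwise limits of polynomials with polynomial-size circuits.

**Theorem C.**

1. If the $n\times n\times n$ hyperdeterminants have polynomial-size circuits, then $\mathrm{VNP}\subseteq\overline{\mathrm{VP}}$.
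2. If the hyperdeterminants of order three and boundary format have polynomial-size circuits, then $\mathrm{VP}=\mathrm{VNP}$.

If VNP-hardness is defined by Valiant's projections, the cubical conjecture is false.

**Theorem D.** For $n\ge3$, no nonconstant multilinear polynomial arises from the $n\times n\times n$ hyperdeterminant by an affine-linear substitution. In particular, for $m\ge5$, the permanent $\operatorname{per}_m$ is not a projection of a cubical hyperdeterminant of order three, of any size.

Some refinements remain open. We do not prove #P-hardness for tensors that are both cubical and 0/1. We do not remove the closure in Theorem C(1). Theorem C(2) is an implication between circuit bounds, and does not exhibit the permanent as a projection.

### Method

Holweck and Oeding [HO] restrict a discriminant to a special subspace and read off factors and multiplicities from points of tangency. We use this idea to build reductions. We restrict to sums of about $3n/2$ rank-one tensors, whose points of tangency are indexed by set partitions. The main difficulty is to exclude all other singular points using numbers of polynomial length. Lemma 1 does this.

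### Standard facts

We use the following facts from [GKZ].

- **(G1)** $\operatorname{Det}$ is a relative invariant of $\prod_i GL_{n_i}$ (§14.1).
- **(G2)** In format $(k_1+1)\times(k_2+1)\times(k_3+1)$, its degree is the coefficient of $z^k$ in $(1-e_2(z)-2e_3(z))^{-2}$, where the $e_i$ are the elementary symmetric polynomials (§14.2). Setting $z_i=1/3$ shows that the degree in format $n\times n\times n$ is less than $27^n$.
- **(G3)** A tensor of format $(N+1)\times(k+1)\times(N-k+1)$ is a list of $N+1$ bilinear forms. Its hyperdeterminant is homogeneous of degree $\binom Nk$ in each form. It vanishes exactly when the forms have a common zero in $\mathbb P^k\times\mathbb P^{N-k}$ (§§14.2–14.3).
- **(G4)** A smooth point of $\{\operatorname{Det}=0\}$ is a tensor with exactly one singular point. That point is a *node*: the Hessian in an affine chart is nondegenerate (§1.1; see also [D]).

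The permanent is #P-hard on 0/1 matrices and VNP-complete, and counting independent sets is #P-hard [V]. Divisions can be eliminated, and Taylor expansions truncated, at a cost polynomial in the circuit size and the degree of the output [S].

## 2. A gradient inequality

An $N\times n$ matrix $A$ with $N\ge n$ is *in general position* if the submatrix $A_S$ is invertible for every set $S$ of $n$ rows. Call $H\ge2$ a *bound* for $A$ if, whenever $A_S$ is invertible, the absolute values of the entries of $A_S^{-1}$ sum to at most $H$, and the same holds for $AA_S^{-1}$.

If $q$ is a positive integer and $qA$ has integer entries of absolute value at most $K\ge 2$, Cramer's rule gives the bound $Nnq\,n!K^n$. So a bound is computable in polynomial time, without knowing whether $A$ is in general position.

Let $A_1,\dots,A_d$ be matrices of sizes $N\times n_i$, in general position, with common bound $H$. Put
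$$\Lambda=(2H^2)^{d+2}.$$
Let $\lambda_1,\dots,\lambda_N$ be nonzero complex numbers with $|\lambda_{k+1}|\ge\Lambda|\lambda_k|$, and define
$$T(x^1,\dots,x^d)=\sum_{k=1}^N\lambda_k\prod_{i=1}^d(A_ix^i)_k.\tag{1}$$
Given nonzero vectors $x^i$, scale them so that $a^i=A_ix^i$ satisfies $\|a^i\|_\infty=1$.

**Lemma 1.** With this normalization,
$$\|\nabla T(x)\|_\infty\ge\frac U{2H},\qquad\text{where }U=\max_{i,k}\Big|\lambda_k\prod_{j\ne i}a^j_k\Big|.$$

*Proof.* We first observe that
$$\text{at most }n_i-1\text{ entries of }a^i\text{ have absolute value less than }1/H.\tag{2}$$
Indeed, if $S$ consisted of $n_i$ such positions, then $a^i=A_i(A_i)_S^{-1}a^i_S$ would have norm less than 1.

Suppose the inequality fails, so $U>0$. Choose $i$ attaining the maximum. Write $A=A_i$, $n=n_i$ and $u_k=\lambda_k\prod_{j\ne i}a^j_k$. The gradient with respect to $x^i$ is $A^{\mathsf T}u$, so
$$\|u\|_\infty=U,\qquad\|A^{\mathsf T}u\|_\infty<U/(2H).$$

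We claim that at least $n+1$ entries of $u$ have absolute value at least $U/(2H)$. Otherwise all such positions lie in an $n$-set $S$. Then
$$u_S=(A_S^{-1})^{\mathsf T}A^{\mathsf T}u-(A_{S^c}A_S^{-1})^{\mathsf T}u_{S^c}$$
gives $\|u_S\|_\infty<U$. The entries outside $S$ are also smaller than $U$, a contradiction.

By the claim and (2), two distinct indices $k$ satisfy both $|u_k|\ge U/(2H)$ and $|a^i_k|\ge1/H$. For either index, the term $m_k=\lambda_k\prod_ja^j_k=a^i_ku_k$ satisfies
$$U/(2H^2)\le|m_k|\le U.$$
For every $j$, the definition of $U$ gives $|m_k|\le|a^j_k|U$. Hence $1/(2H^2)\le|a^j_k|\le1$ for all $j$, and
$$U/(2H^2)\le|\lambda_k|\le U(2H^2)^d.$$
So two of the $|\lambda_k|$ differ by a factor of at most $(2H^2)^{d+1}<\Lambda$, a contradiction. ∎

**Corollary 2.** Suppose also that $\sum_i(n_i-1)<2N$. Then $T+E$ is nondegenerate whenever all entries of $E$ have absolute value less than $|\lambda_1|/(2H^{2d-1})$.

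*Proof.* By (2) and counting, some $k$ has $|a^i_k|<1/H$ for at most one $i$. Thus $U\ge|\lambda_1|H^{1-d}$, and $\|\nabla T(x)\|_\infty\ge|\lambda_1|/(2H^d)$. Since $x^i=(A_i)_S^{-1}a^i_S$, we have $\|x^i\|_1\le H$. So $\|\nabla E(x)\|_\infty<|\lambda_1|/(2H^d)$. ∎

## 3. Proof of Theorem A

We encode subset sums as minors of modified Vandermonde matrices, an idea from Khachiyan [Kh] and Erickson [E].

**A double cover.** Relabel the factors so that $n_1$ and $n_2$ are the second and third largest sides. Set
$$N=\Big\lfloor\tfrac12\sum_i(n_i-1)\Big\rfloor+1.$$
Then $\sum_i(n_i-1)<2N$, and admissibility gives $n_i\le N$ for all $i$. Also
$$N\ge n_1+\lfloor(n_2-1)/2\rfloor\ge n_1+h.$$

Arrange $1,\dots,N$ on a circle. Lay consecutive intervals $Z_1,\dots,Z_d$ around it, of lengths
$$n_1,\quad n_2,\quad n_3-1,\quad\dots,\quad n_d-1.$$
Each length is at most $N$ and the total is at least $2N$. So every index lies in at least two intervals. Moreover,
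$$|Z_1\setminus Z_2|=\min(n_1,N-n_2)\ge h,\qquad|Z_2\setminus Z_1|=\min(n_2,N-n_1)\ge h.$$
Choose distinct indices $\alpha_1,\dots,\alpha_h\in Z_1\setminus Z_2$ and $\beta_1,\dots,\beta_h\in Z_2\setminus Z_1$.

**The tensor.** Put $R=2W+1$. Define distinct integers
$$t_{\alpha_j}=R\alpha_j+w_j,\qquad t_{\beta_j}=R\alpha_j,\qquad t_k=Rk\ \text{ for all other }k.$$
For $i=1,2$, put $\sigma_i=W+R\sum_{k\in Z_i}\lfloor t_k/R\rfloor$, and let the $k$th row of $A_i$ be
$$\big(1,\ t_k,\ \dots,\ t_k^{n_i-2},\ t_k^{n_i}-\sigma_it_k^{n_i-1}\big).$$
A set $S$ of $n_i$ rows is dependent exactly when $\prod_{k\in S}(X-t_k)$ lies in the span of $1,\dots,X^{n_i-2},X^{n_i}-\sigma_iX^{n_i-1}$. This is equivalent to
$$\sum_{k\in S}t_k=\sigma_i.\tag{3}$$
For $i\ge3$, let $A_i$ be the Vandermonde matrix with rows $(1,t_k,\dots,t_k^{n_i-1})$.

Compute a common integer bound $H$ and define $T$ by (1), with $\lambda_k=\Lambda^k$. This takes polynomial time.

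**No-instances.** Reducing (3) modulo $R$ would give a subfamily of the $w_j$ with total $W$. So (3) never holds, and all $A_i$ are in general position. Corollary 2 gives the conclusion, since $\Lambda>2H^{2d-1}$.

**Yes-instances.** Suppose $\sum_{j\in J}w_j=W$. Let $\pi$ be the permutation exchanging $\alpha_j$ and $\beta_j$ for each $j\in J$. It preserves $\lfloor t_k/R\rfloor$, so $\pi Z_i$ satisfies (3) for $i=1,2$. For $i\ge3$, the set $\pi Z_i$ has only $n_i-1$ elements.

Hence, for every $i$, there is a nonzero rational $x^i$ such that $A_ix^i$ vanishes on $\pi Z_i$. These sets still cover each index twice. Each summand of (1) thus has two vanishing factors, and $x$ is a singular point.

**Symmetric tensors.** If the format is $n\times n\times n$ with $n$ even, then $2N=3n-2$. Use intervals of lengths $n,n-1,n-1$, and take $A_2=A_3=A_1$. Both set differences still have at least $n/2-1\ge h$ elements. Condition (3) is now needed only for $\pi Z_1$, and the rest of the proof is unchanged. ∎

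## 4. Two product formulas

We now identify vectors with polynomials in $X$, and write $x_j$ for the coefficient of $X^j$ in $x$. For a list of numbers $s_k$ and an index set $S$, write $s^S=\prod_{k\in S}s_k$ and $s(S)=\sum_{k\in S}s_k$.

### Cubical format

Let $n=2r+1$, and let $x,y,z$ have degree at most $2r$. Let $s_1,\dots,s_{3r}$ be distinct, and let $t_1,\dots,t_{3r}$ be distinct. Take any common bound $H$ for the two $3r\times n$ Vandermonde matrices, and put
$$T_0(x,y,z)=\sum_{k=1}^{3r}\Lambda^kx(s_k)y(t_k)z(t_k).$$
There are $M=(3r)!/(r!)^3\le27^r$ ordered partitions $\pi=(I,J,K)$ of $\{1,\dots,3r\}$ into three $r$-sets. For each one, define
$$P_\pi=\Big(\prod_{k\notin I}(X-s_k),\ \prod_{k\notin J}(X-t_k),\ \prod_{k\notin K}(X-t_k)\Big).$$

**Proposition 3.** There is a constant $c\ne0$ such that, for every tensor $G$,
$$\operatorname{Det}(T_0+\eta G)=c\,\eta^M\prod_\pi G(P_\pi)+O(\eta^{M+1}).$$

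*Proof.* At a singular point of $T_0$, Lemma 1 gives $U=0$. So for each $k$, at least two of $x(s_k),y(t_k),z(t_k)$ vanish. This requires $6r$ zeros, and each polynomial has at most $2r$. The point is therefore some $P_\pi$. Conversely, each $P_\pi$ is singular.

Work in the affine chart where $x,y,z$ are monic. The $6r$ values
$$x(s_k)\ (k\notin I),\qquad y(t_k)\ (k\notin J),\qquad z(t_k)\ (k\notin K)$$
are coordinates centred at $P_\pi$. Each summand of $T_0$ is a unit times a product of two of these coordinates, and these pairs are disjoint. So $P_\pi$ is a node.

For small $E$, the implicit function theorem gives a unique critical point of $T_0+E$ near $P_\pi$. Its critical value is a holomorphic function
$$\varphi_\pi(E)=E(P_\pi)+O(\|E\|^2).$$
By compactness of $(\mathbb P^{2r})^3$, all singular points of $T_0+E$ lie near the $P_\pi$. Thus, near $T_0$, the set $\{\operatorname{Det}=0\}$ is the union of the smooth hypersurfaces $\{\varphi_\pi=0\}$. These have distinct tangent hyperplanes.

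An irreducible polynomial is reduced as an analytic germ. Hence $\operatorname{Det}(T_0+E)$ is a unit times $\prod_\pi\varphi_\pi(E)$. Now put $E=\eta G$. ∎

The last two paragraphs are the usual local description of a dual variety, as in [D] and [HO, §2].

### Boundary format

Let $1\le k\le N-1$, $\deg x\le k$ and $\deg y\le N-k$. For lists $s,t$ of length $N$ and a $k$-set $S$, put
$$x_S=\prod_{i\in S}(X+s_i),\qquad y_S=\prod_{i\notin S}(X+t_i).$$
The next statement is an instance of the classical Poisson product formula.

**Proposition 4.**

1. Suppose each of the lists $s,t$ has distinct entries, and put $F_i=x(-s_i)y(-t_i)$. There is $c\ne0$ such that, for all bilinear forms $g$,
$$\operatorname{Det}(F_1,\dots,F_N,g)=c\prod_{|S|=k}g(x_S,y_S).$$
2. Suppose $s=t$, with repetitions allowed. Let $\psi_1,\dots,\psi_N$ be a basis of the linear forms on polynomials of degree at most $N$ that annihilate $P=\prod_i(X+s_i)$. Put $F_i=\psi_i(xy)$ and $g_0=x_ky_{N-k}$. Then $\operatorname{Det}(F,g_0)\ne0$, and
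$$\frac{\operatorname{Det}(F,g)}{\operatorname{Det}(F,g_0)}=\prod_{|S|=k}g(x_S,y_S).$$

*Proof.* (1) Counting roots shows that the common zeros of the $F_i$ are exactly the $\binom Nk$ distinct points $(x_S,y_S)$. By (G3), the two sides have the same zeros and the same degree in $g$. The right side is a product of non-proportional linear forms, so the identity follows.

(2) A common zero of $F$ and $g_0$ would have $xy=0$, which is impossible. By (G1), the ratio is independent of the basis $\psi$. If the $s_i$ are distinct, take evaluations at the $-s_i$ as the basis and apply (1). The general case follows by continuity, using the basis $f\mapsto f_j-P_jf_N$ for $0\le j<N$. ∎

## 5. Counting and circuits in cubical format

Let $m\ge3$, and let $\mathcal E\subseteq[m]^2$ be a bipartite graph. Put $r=m^2$, $n=2r+1$ and $b=m+1$. Let $s_1,\dots,s_{3r}$ list the numbers $b^i+b^{m+j}$ for $(i,j)\in\mathcal E$, followed by padding numbers $b^{2m+1},b^{2m+2},\dots$. Put
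$$\sigma=b+b^2+\dots+b^{m+r}.$$
No carries occur in base $b$. So $s(I)=\sigma$ exactly when $I$ consists of a perfect matching and the first $r-m$ padding indices. Every such $I$ has size $r$.

For $0<\theta<1$, define the linear form
$$\ell_\theta(x)=x_{2r-1}+(s_1+\dots+s_{3r}-\sigma+\theta)\,x_{2r}.$$
For every $r$-set $I$,
$$\ell_\theta\Big(\prod_{k\notin I}(X-s_k)\Big)=s(I)-\sigma+\theta\ne0.\tag{4}$$
Each $I$ is the first part of $B=\binom{2r}r$ ordered partitions.

### Proof of Theorem B(1)

Take $t_k=k$ and $\delta=100^{-n}$. For $\theta\in\{\delta,2\delta\}$, put $G_\theta=\ell_\theta(x)y_{2r}z_{2r}$.

The tensor $T_0+\eta G_\theta$ has the form (1), with $3r+1$ summands and weights $\eta,\Lambda,\dots,\Lambda^{3r}$. Its first matrix is in general position by (4). The other two are in general position because a nonzero polynomial of degree less than $2r$ cannot have $2r$ roots. Choose $H$ to bound all these matrices, for both values of $\theta$.

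By Corollary 2, $T_0+\eta G_\theta$ is nondegenerate for all complex $\eta$ with $0<|\eta|\le1$. Together with Proposition 3 and (4), this shows that the polynomial
$$f_\theta(\eta)=\eta^{-M}\operatorname{Det}(T_0+\eta G_\theta)$$
has no zeros in the closed unit disc. Its degree is less than $27^n$. Factor it into linear factors and use $\big|\log_2|1+u|\big|\le2|u|$ for $|u|\le1/4$. This gives
$$\big|\log_2|f_\theta(\delta)/f_\theta(0)|\big|\le2\cdot27^n\delta.$$

Proposition 3 also gives
$$\frac{f_{2\delta}(0)}{f_\delta(0)}=\prod_{(I,J,K)}\frac{s(I)-\sigma+2\delta}{s(I)-\sigma+\delta}.$$
A factor equals 2 if $s(I)=\sigma$. Otherwise it lies within $2\delta$ of 1. If $\mu$ is the number of perfect matchings, we obtain
$$\left|\ \log_2\left|\frac{\operatorname{Det}(T_0+\delta G_{2\delta})}{\operatorname{Det}(T_0+\delta G_\delta)}\right|-B\mu\ \right|\le8\cdot27^n\delta<1.$$

Both tensors have rational entries of polynomial length. Multiplying both by a common denominator preserves the ratio. Two oracle calls therefore determine $B\mu$ within $2\cdot2^{n/2}+1$. This is less than $B/2$, since $B\ge4^r/(2r+1)$ and $r\ge9$. Rounding recovers $\mu$. ∎

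### Proof of Theorem C(1)

Take $\mathcal E=[m]^2$. Let $t$ vary near $t^0=(1,\dots,3r)$, and fix a bound $H$ valid throughout this neighbourhood. Put
$$G_{\theta,\tau}=\ell_\theta(x)y_{2r}z_{2r}+\tau x_{2r}y_0z_0,\qquad\Pi=t_1\cdots t_{3r}.$$
Then $G_{\theta,\tau}(P_\pi)=s(I)-\sigma+\theta+\tau\Pi t^I$. Consider
$$R(t)=\frac{\operatorname{Det}(T_0+\eta G_{\theta,\tau})}{\operatorname{Det}(T_0+\eta G_{\theta,0})}.$$
By Proposition 3, the numerator and denominator are divisible by $\eta^M$ as polynomials in $(t,\eta)$. After this cancellation, the denominator is nonzero at $(t^0,0)$, and
$$\lim_{\eta\to0}R(t)=\prod_{|I|=r}\Big(1+\frac{\tau\Pi t^I}{s(I)-\sigma+\theta}\Big)^B.$$
Consequently,
$$\lim_{\theta\to0}\ \lim_{\tau\to0}\ \lim_{\eta\to0}\ \frac{\theta\,(R(t)-1)}{\tau B\Pi}=\sum_{s(I)=\sigma}t^I.\tag{5}$$
Each limit is uniform near $t^0$, so the Taylor coefficients at $t^0$ converge.

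Suppose $\operatorname{Det}$ has polynomial-size circuits. For fixed $\theta,\tau$ and small $\eta\ne0$, the function inside the limits is a quotient of polynomials with polynomial-size circuits. Its denominator is nonzero at $t^0$. So its Taylor polynomial of degree $r$ has a circuit of size polynomial in $m$, independently of the three constants.

The right side of (5) has degree $r$, so it is a limit of such polynomials. Setting the padding variables to 1 gives $\operatorname{per}_m$. ∎

## 6. Circuits and 0/1 inputs in boundary format

### Proof of Theorem C(2)

Suppose the $s_i$ are distinct $Q$th roots of unity. Apply Proposition 4(1) with
$$g=x_ky_{N-k}-2x_0y_{N-k}+\tau x_ky_0.$$
Write the hyperdeterminant as $D_0+\tau D_1+O(\tau^2)$. For distinct $t_i$, we have $D_0\ne0$ and
$$\frac{D_1}{D_0}=\sum_{|S|=k}\frac{t^{S^c}}{1-2s^S}.$$
Running a circuit for $\operatorname{Det}$ modulo $\tau^2$ computes $D_0$ and $D_1$ with constant-factor overhead. Sum over $k$, adding the terms $k=0,N$ directly. Under the hypothesis, we obtain a circuit with divisions, of size polynomial in $N$, for
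$$\Phi(t)=\sum_S\frac{t^{S^c}}{1-2s^S}=\frac1{1-2^Q}\sum_{j=0}^{Q-1}2^j\prod_{i=1}^N(t_i+s_i^j).\tag{6}$$

Choose distinct odd primes $p_e>m^2$, bounded by a polynomial in $m$, for $e\in[m]^2$. Put $Q=\prod_ep_e$. Let $\omega_e$ be a primitive $p_e$th root of unity, and put $\zeta_e=\omega_e^{Q/p_e}$, which is also primitive. Each $j$ has unique digits $0\le j_e<p_e$ with
$$j\equiv\sum_ej_eQ/p_e\pmod Q.$$
Then $\omega_e^j=\zeta_e^{j_e}$. Use the following polynomially many pairs $(s_i,t_i)$.

| Index | $s_i$ | $t_i$ |
|---|---|---|
| $e$ and $1\le a\le p_e-2$ | $\omega_e^a$ | $-\zeta_e^{a+1}$ |
| $\{e,f\}$, distinct cells in a common row or column | $\omega_e\omega_f$ | $-\zeta_e\zeta_f$ |
| $e$ | $\omega_e^{-1}$ | a variable $Y_e$ |

The $s_i$ are distinct, and so are the $t_i$ for generic $Y$.

A factor $t_i+s_i^j$ of the first kind vanishes exactly when $j_e\equiv1+a^{-1}\pmod{p_e}$. Together, these factors exclude all digits other than 0 and 1. A factor of the second kind vanishes exactly when $j_e=j_f=1$. The surviving terms in (6) therefore correspond to the matchings $\mathcal M=\{e:j_e=1\}$, not necessarily perfect.

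For a surviving term, $\sum_ej_e/p_e<1$, so $j=\sum_ej_eQ/p_e$ as integers. Hence $2^j$ has the form $\prod_e\gamma_e^{j_e}$.

Every factor of the first two kinds also has this form, up to a nonzero constant. For the second kind, only $(j_e,j_f)=(0,0),(1,0),(0,1)$ occur, and any three nonzero values can be written as $\gamma\gamma_e^{j_e}\gamma_f^{j_f}$. Thus, for nonzero constants $\kappa,\kappa_e$,
$$\frac{\Phi}{\prod_e(Y_e+1)}=\kappa\sum_{\mathcal M}\prod_{e\in\mathcal M}\xi_e,\qquad\xi_e=\kappa_e\frac{Y_e+\zeta_e^{-1}}{Y_e+1}.$$

Each substitution $Y_e\mapsto\xi_e$ is an invertible Möbius map. So $\sum_{\mathcal M}\prod_{e\in\mathcal M}\xi_e$ has a polynomial-size circuit with divisions. Eliminate the divisions and take the homogeneous part of degree $m$. The result is $\operatorname{per}_m(\xi)$. ∎

### Proof of Theorem B(2)

For a list $L$ of roots of unity, let $\nu_k(L)$ count the $k$-sets of positions whose entries have product 1. Put $C_L(w)=\sum_k\nu_k(L)w^k$.

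**Step 1: a hard list.** Let $\Gamma$ be a graph on $\{1,\dots,h\}$ with at least one edge. By Chinese remaindering, it suffices to count its independent sets modulo each of the first $h$ primes $\ell\ge5$.

Fix $\ell$, and let $q$ be the least prime exceeding $\max(\ell,h)$. For each vertex $v$, let $p_v$ be the least prime with
$$p_v\equiv2\pmod\ell,\qquad p_v\equiv1\pmod{\ell-1},\qquad p_v\equiv v\pmod q.$$
These primes are distinct and at least 5. They are polynomially bounded by Linnik's theorem, which says that the least prime in a reduced class modulo $K$ is $K^{O(1)}$.

Let $L$ list the primitive $p_up_v$th roots of unity, for all edges $uv$. Put $Q=\prod_vp_v$. Orthogonality of characters gives
$$Q\,C_L(-1)=\sum_{j\bmod Q}\ \prod_{\rho\in L}(1-\rho^j).$$
Let $U=\{v:p_v\mid j\}$. The cyclotomic polynomials satisfy $\Phi_p(1)=p$ and $\Phi_{pp'}(1)=1$ for distinct primes $p,p'$. So an edge $uv$ contributes the factor 0 if both ends lie in $U$, the factor $p_v^{p_u-1}$ if only $u$ does, and 1 if neither does.

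Each $U$ arises from $\prod_{v\notin U}(p_v-1)$ values of $j$. All these nonzero weights are 1 modulo $\ell$. Therefore $Q\,C_L(-1)$ is congruent modulo $\ell$ to the number of independent sets. It remains to compute $C_L$.

**Step 2: equations with 0/1 coefficients.** Put $D=|L|$, and write
$$\prod_{\rho\in L}(X+\rho)=\sum_{j=0}^De_jX^{D-j}.$$
The $e_j$ are integers computable in polynomial time, and $e_0=1$. Put $M_j=\max_{i\le j}|e_i|$. The power sums of $L$ have absolute value at most $D$, so Newton's identities give $M_j\le DM_{j-1}$.

Every integer of absolute value at most $DM_j$ equals $\sum_{i\le j}d_ie_i$ for some integers $|d_i|\le D$. This is clear for $j=0$, and follows by induction if $M_j=M_{j-1}$. Otherwise $M_j=|e_j|$; divide by $e_j$ and apply induction to the remainder. In particular, we can efficiently write
$$e_j=\sum_{i<j}d_ie_i,\qquad|d_i|\le D,\qquad\text{for each }j\ge1.\tag{7}$$

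Let $c$ be the least power of 3 exceeding $2D$. Let $L'$ list the roots with $\rho^{c^2}=1$ and $\rho^c\ne1$. Then
$$P=\prod_{\rho\in L\sqcup L'}(X+\rho)=\Big(\sum_je_jX^{D-j}\Big)\sum_{i=0}^{c-1}(-1)^iX^{ci}.$$
The coefficients of $P$ consist of zeros and of at least $D$ copies of each of $e_j$ and $-e_j$, for each $j$.

Order the coefficient positions as follows: a copy of $e_0$, a copy of $-e_0$, the remaining copies of $\pm e_0$ and the zeros, the copies of $\pm e_1$, the copies of $\pm e_2$, and so on. By (7), for every position after the first, we can find a set of earlier positions whose coefficients sum to the negative of its coefficient.

Let $N=\deg P$. We have found $N$ linear forms $\psi_i$ with 0/1 coefficients that annihilate $P$. They are triangular, hence independent.

**Step 3: the oracle calls.** Apply Proposition 4(2) to the list $s=L\sqcup L'$, with $g=(x_k+x_0)y_{N-k}$. Both $(F,g)$ and $(F,g_0)$ are 0/1 tensors, and
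$$\frac{\operatorname{Det}(F,g)}{\operatorname{Det}(F,g_0)}=\prod_{|S|=k}(1+s^S).$$
Squaring permutes the list $s$, so it permutes the multiset of products $s^S$. For $\zeta\ne1$, we have $1+\zeta=(1-\zeta^2)/(1-\zeta)$. The factors with $s^S\ne1$ therefore multiply to 1, and the ratio equals
$$2^{\nu_k(L\sqcup L')}.$$

Two oracle calls determine this exponent for each $1\le k\le N-1$. Also $\nu_0=\nu_N=1$. So we know $C_{L\sqcup L'}$.

The orders of the roots in $L$ are coprime to those in $L'$, so $C_{L\sqcup L'}=C_LC_{L'}$. Dynamic programming in $\mathbb Z/c^2$ computes $C_{L'}$ in polynomial time. Polynomial division then gives $C_L$. ∎

## 7. Proof of Theorem D

A nonconstant multilinear polynomial has degree exactly one on some line parallel to a coordinate axis. So it suffices to rule out an identity
$$\operatorname{Det}(T+tS)=ct,\qquad c\ne0,\tag{8}$$
in format $n\times n\times n$ with $n\ge3$. The statement about permanents follows, because the $2\times2\times2$ hyperdeterminant has degree 4.

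We use the hyperbolicity theorem of Griffiths and Schmid [GS, §9]: every horizontal holomorphic map from $\mathbb C$ to a period domain is constant. The universal cover of $\mathbb C^*$ is $\mathbb C$. Hence, in a smooth projective family over $\mathbb C^*$, the Hodge filtration on primitive cohomology is flat.

Assume (8). Put $e=n-2\ge1$ and
$$V_t=\{(x,y)\in\mathbb P^{n-1}\times\mathbb P^{n-1}:(T+tS)(x,y,\cdot)=0\}.$$
This variety is cut out by $n$ bilinear forms $f_1,\dots,f_n$. A linear dependence $z$ among their differentials at $(x,y)\in V_t$ is exactly a singular point $(x,y,z)$ of $T+tS$.

So for $t\ne0$, the variety $V_t$ is a smooth complete intersection of dimension $e$. It is connected by the Lefschetz theorem and has trivial canonical bundle by adjunction. The Poincaré residue gives a generator $\Omega_t$ of $H^{e,0}(V_t)$, depending holomorphically on $t$.

By hyperbolicity, $[\Omega_t]$ is locally a scalar multiple of a flat class. Hence, for any continuous family of $e$-cycles $\gamma_t$ over an interval of positive $t$, the ratio
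$$\frac{\big|\int_{\gamma_t}\Omega_t\big|^2}{\big|\int_{V_t}\Omega_t\wedge\overline{\Omega_t}\big|}\tag{9}$$
is constant.

By (8), $T$ is a smooth point of $\{\operatorname{Det}=0\}$. By (G4), it has a unique singular point $(x^0,y^0,z^0)$, which is a node. Choose coordinates with $z^0=(0,\dots,0,1)$. By uniqueness, $df_1,\dots,df_{n-1}$ are independent at $(x^0,y^0)$ for $t=0$. The node condition says that $f_n$ has a nondegenerate critical point on $\{f_1=\dots=f_{n-1}=0\}$.

The holomorphic Morse lemma with parameters now gives local coordinates in which
$$V_t=\{w_0^2+\dots+w_e^2=\varphi(t)\},\qquad\Omega_t=u(w,t)\frac{dw_1\wedge\dots\wedge dw_e}{w_0}.$$
Here $u(0,0)\ne0$, $\varphi(0)=0$, and $\varphi(t)\ne0$ for small $t\ne0$. On the vanishing sphere $\gamma_t=\sqrt{\varphi(t)}\,S^e$, rescaling gives
$$\Big|\int_{\gamma_t}\Omega_t\Big|^2=(C+o(1))\,|\varphi(t)|^{e-1},\qquad C>0.$$

The denominator of (9) is bounded below as $t\to0$, as one sees by integrating near a smooth point of $V_0$. If $e=1$, it tends to infinity. Indeed, the local curve is then $vv'=\varphi(t)$, and $\Omega_t$ is a unit times $dv/v$.

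For every $e\ge1$, the ratio (9) is therefore positive for small $t>0$ and tends to zero. This contradicts its constancy. ∎
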